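\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ud}{\mathrm d}

\begin{document}

\title[Exact resolvent criteria for decay]
{Exact resolvent criteria for the decay of operator semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the decay rate of the classical solutions of any bounded
semigroup on a Hilbert space is given, up to constants and a rescaling of
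time, by an explicit formula in the norms of the resolvent. For
contraction semigroups we characterize the decay of $T(t)B$, for every
commuting operator $B$ and a wide class of rates, by one bound in the right
half-plane. This answers a question of Batty, Chill and Tomilov: their
transference theorem has a converse for contraction semigroups, but not for
bounded ones. Finally, every growth function with concave logarithm, and in
particular every regularly varying one of positive index, is realized by a
damped wave equation on the hemisphere.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background, motivation and main results}

Let $-A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert
space $X$. When the semigroup is not exponentially stable, the classical
solutions of $\dot u+Au=0$ may still decay at a common rate, which is
measured by $\|T(t)(I+A)^{-1}\|$. The model example is the damped wave
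equation
\begin{equation}\label{wave}
u_{tt}+a(x)u_t-\Delta u=0\ \text{ in }\R_+\times\Omega,\qquad
u=0\ \text{ on }\R_+\times\partial\Omega,
\end{equation}
on a compact connected Riemannian manifold $\Omega$ with boundary, where
$0\le a\in L^\infty(\Omega)$. Here $X=H^1_0(\Omega)\times L^2(\Omega)$ and
$A(u,v)=(-v,-\Delta u+av)$. As $A$ is invertible, $(I+A)^{-1}$ may be
replaced by $A^{-1}$.

Since the work of Lebeau \cite{Le} and Burq \cite{Bu}, such rates have been
derived from the growth of
\begin{equation}\label{defM}
M(s)=\sup\{\|(ir+A)^{-1}\|:|r|\le s\}.
\end{equation}
Batty and Duyckaerts \cite{BD} proved upper and lower bounds on Banach
spaces which differ by a logarithm. On Hilbert spaces the logarithm was
removed by Borichev and Tomilov \cite{BT} for polynomial $M$, by Batty,
Chill and Tomilov \cite{BCT} for a class of regularly varying $M$, and by
Rozendaal, Seifert and Stahn \cite{RSS} for all $M$ of positive increase.
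See \cite{CST} for a survey.

Outside this class the function $M$ does not determine the rate. If
$M(s)\asymp\log s$, the rate may be $e^{-c\sqrt t}$ or $e^{-ct}$ (Example
\ref{jordan}). Both of these rates occur for damped waves without geometric
control \cite{BC,Jin}. A description valid for all semigroups must therefore
use the resolvent off the imaginary axis. For $t>0$ and $x\ge0$ let
\[
e_t(x)=\int_0^te^{x\tau}\,\ud\tau .
\]
With the convention $\|(A-z)^{-1}\|=\infty$ for $z\in\sigma(A)$, define
\begin{equation}\label{defPhi}
\begin{split}
\sigma_t(A)&=\big\{z:\Re z\ge0,\ \|(A-z)^{-1}\|\ge e_t(\Re z)\big\},\\
\Phi(t)&=\sup_{z\in\sigma_t(A)}\left|\frac{e^{-tz}}{1+z}\right| ,
\end{split}
\end{equation}
where $\sup\emptyset=0$. Our first result says that at time $t$ the
semigroup behaves as if $A$ were normal with spectrum $\sigma_t(A)$.

\begin{theorem}\label{thmA}
Let $-A$ generate a $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space,
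with $K=\sup_{t\ge0}\|T(t)\|<\infty$. Then
\[
\tfrac16\,\Phi(4Kt)\le\|T(t)(I+A)^{-1}\|\le CK^3\,\Phi(t/5),\qquad t\ge5,
\]
where $C$ is an absolute constant.
\end{theorem}

Nothing is assumed about the spectrum, or about the size or regularity of
the resolvent. The Hilbert space results quoted above follow in a few lines
(Remark \ref{posinc}). Upper bounds from resolvent estimates in regions
around the axis were obtained earlier, on Banach spaces and with logarithmic
corrections, by Stahn \cite{St}.

Next we replace $(I+A)^{-1}$ by an arbitrary bounded operator $B$ commuting
with the semigroup. This allows any set of singularities on the imaginary
axis. The transference theorem \cite[Theorem 4.7]{BCT}, on which the method
of that paper rests, states that
\begin{equation}\label{transf}
\sup_{\lambda\in\C_+}\|B(\lambda+A)^{-1}\|<\infty
\quad\Longrightarrow\quad\|T(t)B\|=\mathrm O(t^{-1}).
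\end{equation}
The converse is left open in \cite[Remark 4.8]{BCT}. Wakaiki \cite{Wa}
characterized the rates $t^{-\beta}$, $0<\beta<1$, by the growth of
$B(\lambda+A)^{-1}$ as $\Re\lambda\to0$. In that range the converse follows
by integrating norms, whereas at $\beta=1$ the integral diverges. We settle
this endpoint, together with the corresponding one for other rates.

A \emph{weight of order} $\alpha>0$ is a function $w=v^\alpha$, where
$v:\R_+\to\R_+$ is continuous, concave and non-decreasing, $v(0)=0$ and
$v\ne0$. Set
\[
g_w(\lambda+A)=\int_0^\infty e^{-\lambda t}T(t)\,\ud w(t),
\qquad\lambda\in\C_+ .
\]
For $w(t)=t^\alpha$ this is $\Gamma(\alpha+1)(\lambda+A)^{-\alpha}$.

\begin{theorem}\label{thmB}
Let $-A$ generate a contraction semigroup $(T(t))_{t\ge0}$ on a Hilbert
space, let $B$ be a bounded operator commuting with it, and let $w$ be a
weight of order $\alpha$. Then
\[
c_\alpha\sup_{t>0}w(t)\|T(t)B\|
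\le\sup_{\lambda\in\C_+}\|g_w(\lambda+A)B\|
\le C_\alpha\sup_{t>0}w(t)\|T(t)B\|,
\]
where $c_\alpha,C_\alpha>0$ depend only on $\alpha$. In particular
\eqref{transf} is an equivalence.
\end{theorem}

For semigroups that are merely bounded the converse of \eqref{transf} is
false (Example \ref{basis}). Among bounded analytic semigroups with
injective generator, its quantitative form characterizes those similar to
contraction semigroups (Proposition \ref{similar}).

The scales in \cite{BCT} were introduced with a view to equations such as
\eqref{wave}, so it is natural to ask which rates occur there. Polynomial
rates occur on tori \cite{AL}, where stretched exponential rates for rough
dampings have also been found \cite{Sh}. Regularly varying rates for a
string with viscoelastic boundary damping appear in \cite{RSS}. We show that
a single manifold carries a full range of rates, from logarithmic to almost
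exponential. Write $f\simeq g$ if $c\,g(Ct)\le f(t)\le C\,g(ct)$ for some
$c,C>0$ and all large $t$.

\begin{theorem}\label{thmC}
Let $\varphi:\R_+\to\R_+$ be concave and unbounded, with
$\varphi(s)\le s/16$. There is a damping $0\le a\le1$ on the round
two-dimensional hemisphere for which \eqref{wave} satisfies
\[
c\,e^{\varphi(cs)}\le M(s)\le C\,e^{\varphi(Cs)},\qquad s\ge1,
\]
and
\[
\|T(t)A^{-1}\|\simeq r_\varphi(t):=
\sup_{s\ge1}\frac1s\exp\big(-te^{-\varphi(s)}\big).
\]
\end{theorem}

The limits of these results should be stated. Theorems \ref{thmA} and
\ref{thmB} concern the passage between resolvents and decay. They do not
advance the harder problem of estimating the resolvent for a given manifold
and damping. In particular they leave untouched the conjecture of Burq and
G\'erard on rough dampings (see \cite{JS}). The factors $4K$ and $1/5$ have
not been optimized, and Theorem \ref{thmC} does not decide which growth
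functions with non-concave logarithm can occur.

\subsection{Strategy}

Plancherel's theorem is used once, in Lemma \ref{test}. That lemma is the
argument of \cite[Theorem 4.7]{BCT} applied to a general measure. Smooth
cut-offs were combined with the same argument in \cite{RSS}. We take a smooth
measure supported at times comparable to $t$. Its Laplace transform is entire
and is concentrated at frequencies of size $1/t$. One can then shift
contours, as in \cite{Le,Bu,BD}, while only a piece of the contour of length
about $1/t$ contributes. This is why no logarithm is lost in Theorem
\ref{thmA}. The lower bound is an approximate eigenvector argument of the
kind found in \cite[Chapter 15]{TE}.

For Theorem \ref{thmB} we split $g_w$ into pieces on which $w$ grows by a
fixed factor. The pieces are not summable. However, the semigroup law relates
each one to the next, and a summation by parts replaces them by pieces which
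are summable at every frequency. The commutant lifting theorem converts this
into an operator estimate.

Theorem \ref{thmC} uses modes concentrated near the equator, in the spirit of
the examples in \cite{Le}. The logarithm of the damping is a Legendre
transform of $\varphi$.

\subsection{Notation and conventions}

All Hilbert spaces are complex and non-zero. We write $\R_+=[0,\infty)$ and
$\C_+=\{\Re\lambda>0\}$. Operator-valued integrals are taken in the strong
sense, and $\widehat f$ denotes the Laplace transform. If $f$ is the Laplace
transform of a finite measure $\mu$ on $\R_+$, then
$f(A)=\int T(t)\,\ud\mu(t)$. The map $f\mapsto f(A)$ is multiplicative. The
positive constants $c$ and $C$ may vary between occurrences.

\section{Transference between resolvents and semigroups}

\subsection{From resolvents to semigroups}

\begin{lemma}\label{test}
Let $(T(t))_{t\ge0}$ be a $C_0$-semigroup on a Hilbert space $X$, bounded by
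$K$, and let $B$ be a bounded operator commuting with it. Let $\nu$ be a
positive measure on $\R_+$ such that $w(t)=\nu[0,t]$ is finite and grows at
most polynomially. Put
\[
G(\lambda)=\int_0^\infty e^{-\lambda\tau}T(\tau)B\,\ud\nu(\tau),
\qquad N=\sup_{\lambda\in\C_+}\|G(\lambda)\|.
\]
Then
\[
\Big(\frac1t\int_0^tw(\tau)^2\,\ud\tau\Big)^{1/2}\|T(t)B\|\le K^2N,
\qquad t>0 .
\]
If $\nu$ is finite, the same holds with $N=\sup_{s\in\R}\|G(is)\|$.
\end{lemma}

\begin{proof}
Fix $x\in X$ and $t>0$. Let $f(\tau)=T(\tau)x$ for $0\le\tau\le t$ and
$f(\tau)=0$ otherwise, and let
$u(\tau)=\int T(r)Bf(\tau-r)\,\ud\nu(r)$. Then $\widehat u=G\widehat f$ on
$\C_+$, and $u(\tau)=w(\tau)T(\tau)Bx$ for $0\le\tau\le t$. Apply
Plancherel's theorem on the line $\Re\lambda=\xi$ and let $\xi\to0+$. (If
$\nu$ is finite, take $\xi=0$.) This gives
\[
\int_0^tw(\tau)^2\|T(\tau)Bx\|^2\,\ud\tau\le N^2K^2t\|x\|^2 .
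\]
It remains to note that $\|T(t)Bx\|\le K\|T(\tau)Bx\|$ for $\tau\le t$.
\end{proof}

\subsection{The converse for contraction semigroups}

We use the commutant lifting theorem in the following form. For a contraction
semigroup on $X$ there are a Hilbert space $\widetilde X\supset X$ and a
strongly continuous unitary group $(U(t))_{t\in\R}$ on $\widetilde X$ with
this property: for each bounded $B$ commuting with the semigroup there is $Y$
commuting with the group such that $\|Y\|=\|B\|$ and
\begin{equation}\label{lift}
T(t)B=PU(t)Y|_X,\qquad t\ge0,
\end{equation}
where $P$ is the orthogonal projection onto $X$. This is
\cite[Theorem II.2.3]{SF} applied to the cogenerator, see
\cite[Section III.8]{SF}. The next inequality of von Neumann type is a
standard consequence.

\begin{lemma}\label{vN}
Let $-A$ generate a contraction semigroup on a Hilbert space, let
$B_1,\dots,B_n$ be bounded operators commuting with it, and let
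$f_1,\dots,f_n$ be Laplace transforms of finite measures on $\R_+$. Then
\[
\Big\|\sum_jf_j(A)B_j\Big\|\le\max_j\|B_j\|\;\sup_{s\in\R}\sum_j|f_j(is)| .
\]
\end{lemma}

\begin{proof}
Write $U(t)=e^{-itH}$ with $H$ self-adjoint, and let $Y_j$ correspond to
$B_j$ as in \eqref{lift}. Each $Y_j$ commutes with the bounded Borel
functions of $H$. With $D_j=|f_j(iH)|^{1/2}$ we obtain, for $x,y\in X$,
\[
\Big|\sum_j\langle f_j(A)B_jx,y\rangle\Big|
=\Big|\sum_j\langle f_j(iH)Y_jx,y\rangle\Big|
\le\max_j\|B_j\|\sum_j\|D_jx\|\,\|D_jy\|.
\]
Now use the Cauchy--Schwarz inequality and
$\|\sum_jD_j^2\|\le\sup_s\sum_j|f_j(is)|$.
\end{proof}

Let $w=v^\alpha$ be a weight. For each integer $j$ with $2^j<\sup v$, let
$t_j$ be the unique point with $v(t_j)=2^j$. By concavity,
\begin{equation}\label{lac}
t_{j+1}\ge2t_j .
\end{equation}
Put $w_j=2^{\alpha j}$ and $E_j(z)=w_je^{-t_jz}$.

\begin{lemma}\label{decomp}
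Let $p\le q$ and $2^{q+1}<\sup v$. There are Laplace transforms
$f_p,\dots,f_{q+1}$ of finite measures on $\R_+$ such that, for $\Re z\ge0$,
\[
\int_{t_p}^{t_{q+1}}e^{-zt}\,\ud w(t)=\sum_{j=p}^{q+1}E_j(z)f_j(z),
\qquad\sum_{j=p}^{q+1}|f_j(z)|\le C_\alpha .
\]
\end{lemma}

\begin{proof}
For $p\le j\le q$ let
\[
\phi_j(z)=\frac1{w_{j+1}-w_j}\int_{t_j}^{t_{j+1}}e^{-z(t-t_j)}\,\ud w(t).
\]
This is the Laplace transform of a probability measure on $[0,\delta_j]$,
where $\delta_j=t_{j+1}-t_j$. On $(t_j,t_{j+1})$ the density
$\alpha v^{\alpha-1}v'$ of $\ud w$ is a product of two monotone functions,
and $0\le v'\le2^j/t_j$ there. Hence the normalized density, extended by
zero, has total variation at most $C_\alpha/t_j$. It follows that
\begin{equation}\label{phi}
|\phi_j(z)|\le\min\Big(1,\frac{C_\alpha}{t_j|z|}\Big),\qquad
|1-\phi_j(z)|\le t_{j+1}|z|,\qquad\Re z\ge0 .
\end{equation}

The integral in the statement equals $(2^\alpha-1)S$, where
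$S=\sum_{j=p}^qE_j\phi_j$. With $\theta=2^{-\alpha}$ we have
$e^{-\delta_jz}E_j=\theta E_{j+1}$, so
\[
S=\sum_{j=p}^qE_j(1-e^{-\delta_jz})\phi_j+\theta\sum_{j=p}^qE_{j+1}\phi_j .
\]
Subtracting $\theta S$ gives
\begin{multline*}
(1-\theta)S=\sum_{j=p}^qE_j(1-e^{-\delta_jz})\phi_j
+\theta\sum_{j=p+1}^qE_j(\phi_{j-1}-\phi_j)\\
+\theta E_{q+1}\phi_q-\theta E_p\phi_p .
\end{multline*}
This identity defines the $f_j$. By \eqref{phi}, every $|f_j|$ is at most
$C_\alpha$, and for $p<j\le q$,
\[
|f_j(z)|\le C_\alpha\min\Big(t_{j+1}|z|,\ \frac1{t_{j-1}|z|}\Big).
\]
By \eqref{lac}, the indices with $t_{j+1}|z|\le1$ and those with
$t_{j-1}|z|\ge1$ contribute convergent geometric series. Besides $p$ and
$q+1$, at most two indices remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Concavity gives $w(\tau)\ge(\tau/t)^\alpha w(t)$ for $\tau\le t$. So the
first inequality follows from Lemma \ref{test}, with
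$c_\alpha=(2\alpha+1)^{-1/2}$.

For the second, assume that $N=\sup_tw(t)\|T(t)B\|<\infty$, and fix
$\lambda\in\C_+$. The operators $B_j=w_je^{-\lambda t_j}T(t_j)B$ commute with
the semigroup and have norm at most $N$. Lemma \ref{decomp}, followed by
Lemma \ref{vN} for the functions $f_j(\lambda+\cdot)$, yields
\[
\Big\|\int_{t_p}^{t_{q+1}}e^{-\lambda t}T(t)B\,\ud w(t)\Big\|
=\Big\|\sum_jf_j(\lambda+A)B_j\Big\|\le C_\alpha N .
\]
Let $p\to-\infty$. If $v$ is unbounded, let $q\to\infty$ as well. If $v$ is
bounded, take the largest admissible $q$. The remaining interval
$(t_{q+1},\infty)$ then has $\ud w$-measure at most $2^\alpha w_{q+1}$, and
$\|T(t)B\|\le N/w_{q+1}$ on it. So it contributes at most $2^\alpha N$.
\end{proof}

\begin{remark}
Theorem \ref{thmB} covers the complete Bernstein functions used in
\cite{BCT}. Let
$\psi(\lambda)=b\lambda+\int_{0+}^\infty\frac{\lambda}{s+\lambda}\,\ud\mu(s)$
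be such a function, not identically zero. Then
$w(t)=bt+\int_{0+}^\infty(1-e^{-t/s})\,\ud\mu(s)$ is a weight of order $1$.
It satisfies $\psi\le w\le2\psi$ and $\int e^{-zt}\,\ud w(t)=\psi(1/z)$.
Hence, for contraction semigroups and with absolute constants,
\[
\sup_{t>0}\psi(t)\|T(t)B\|\asymp
\sup_{\lambda\in\C_+}\big\|\psi\big((\lambda+A)^{-1}\big)B\big\| .
\]
\end{remark}

\subsection{Bounded semigroups}

Multipliers of conditional bases are a familiar source of counterexamples,
going back to Baillon and Cl\'ement \cite{BaCl}.

\begin{example}\label{basis}
Let $(e_n)_{n\ge1}$ be a conditional Schauder basis of $\ell^2$. Every
sequence of bounded variation defines a bounded multiplier of this basis,
with norm controlled by its supremum and its variation. Since the basis is
conditional, some sequence of signs $(\varepsilon_n)$ defines an unbounded
multiplier. Let
\[
Ae_n=2^{-n}e_n,\qquad Be_n=\varepsilon_n2^{-n}e_n .
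\]
Both operators are bounded. The sequences $(e^{-t2^{-n}})_n$ are monotone, so
$T(t)=e^{-tA}$ is a bounded semigroup. Moreover
\[
t\|T(t)B\|\le C\sum_nt2^{-n}e^{-t2^{-n}}\le C,\qquad t>0 .
\]
But $B(\lambda+A)^{-1}e_n\to\varepsilon_ne_n$ as $\lambda\to0+$, so
$B(\lambda+A)^{-1}$ is unbounded on $\C_+$.
\end{example}

\begin{proposition}\label{similar}
Let $-A$ be injective and generate a bounded analytic semigroup on a Hilbert
space. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item The semigroup is similar to a contraction semigroup.
\item There is $C$ such that, for every bounded $B$ commuting with the
semigroup,
\[
\sup_{\lambda\in\C_+}\|B(\lambda+A)^{-1}\|\le C\sup_{t>0}t\|T(t)B\| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Theorem \ref{thmB} shows that (i) implies (ii). Assume (ii). Fix a sector
$\Sigma$ whose half-angle is less than $\pi/2$ and greater than the angle of
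sectoriality of $A$. Let $f$ be bounded and holomorphic on $\Sigma$, with
polynomial decay at $0$ and $\infty$. Put
$B_\varepsilon=f(A)A(I+\varepsilon A)^{-1}$. The Cauchy integral for
$tT(t)B_\varepsilon$, taken over the boundary $\Gamma$ of a slightly smaller
sector, gives
\[
t\|T(t)B_\varepsilon\|\le C\|f\|_\infty\int_\Gamma te^{-t\Re z}\,|\ud z|
\le C\|f\|_\infty .
\]
By dominated convergence in the Cauchy integral,
$B_\varepsilon(\varepsilon+A)^{-1}\to f(A)$ as $\varepsilon\to0+$. Thus
$\|f(A)\|\le C\|f\|_\infty$. By Le Merdy's theorem \cite{LM}, if an injective
sectorial operator $A$ on a Hilbert space has a bounded $H^\infty$-calculus
of angle less than $\pi/2$, then $-A$ generates a semigroup similar to a
contraction semigroup.
\end{proof}

\section{Singularity at infinity: arbitrary rates}

In this section $A$ and $K$ are as in Theorem \ref{thmA}, which is the
combination of Propositions \ref{lower} and \ref{upper}. We use the
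elementary inequalities
\begin{equation}\label{et}
t\le e_t(x)\le te^{tx},\qquad\frac{e_\tau(x)}{e_t(x)}\le\frac\tau t,
\qquad x\ge0,\ 0<\tau\le t .
\end{equation}

\subsection{The lower bound}

\begin{proposition}\label{lower}
For $t\ge1$ one has $\|T(t)(I+A)^{-1}\|\ge\frac16\Phi(4Kt)$.
\end{proposition}

\begin{proof}
Let $z\in\sigma_{4Kt}(A)$ and $x=\Re z$. A point of $\sigma(A)$ is an
approximate eigenvalue of $A$ or the conjugate of an eigenvalue of $A^*$. So,
replacing $(A,z)$ by $(A^*,\bar z)$ if necessary, we can find a unit vector
$u\in\dom(A)$ with $\|(A-z)u\|\le2/e_{4Kt}(x)$. Since
\[
T(t)u-e^{-zt}u=-\int_0^te^{-z(t-\tau)}T(\tau)(A-z)u\,\ud\tau,
\]
it follows from \eqref{et} that
\[
\|T(t)u-e^{-zt}u\|\le2Ke^{-xt}\frac{e_t(x)}{e_{4Kt}(x)}\le\frac12e^{-xt}.
\]
Hence $\|T(t)u\|\ge\frac12e^{-xt}\ge\frac12e^{-4Kxt}$. On the other hand,
$\|(I+A)u\|\le|1+z|+2\le3|1+z|$. Divide, and take the supremum over $z$.
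\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
For $t\ge1$ one has $\|T(5t)(I+A)^{-1}\|\le CK^3\Phi(t)$.
\end{proposition}

\begin{proof}
Fix a smooth function $\chi\ge0$ supported in $[3,4]$, with integral $1$.
Integrating by parts twice, we see that
\begin{equation}\label{chi}
|\widehat\chi(\zeta)|\le\frac{Ce^{-3\Re\zeta}}{1+|\zeta|^2},
\qquad\Re\zeta\ge-\tfrac12 .
\end{equation}
Apply Lemma \ref{test} at time $5t$, with $B=(I+A)^{-1}$ and
$\ud\nu(\tau)=t^{-1}\chi(\tau/t)\,\ud\tau$. As $w=1$ on $[4t,5t]$,
\begin{equation}\label{red}
\|T(5t)(I+A)^{-1}\|\le\sqrt5\,K^2\sup_{s\in\R}\|G(is)\| .
\end{equation}
Fix $s\in\R$ and $\varepsilon>\Phi(t)$. It suffices to show that
$\|G(is)\|\le CK\varepsilon$.

We have $G(is)=\int_0^\infty k(\tau)T(\tau)\,\ud\tau$, where $k$ is the
convolution on $\R_+$ of $e^{-is\tau}\ud\nu(\tau)$ with $e^{-\tau}$. The
Laplace transform of $k$ is
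\[
F(z)=\frac{\widehat\chi(t(z+is))}{1+z},\qquad\Re z>-1 .
\]
For $\Re z<0$ one has
$(A-z)^{-1}=\int_0^\infty e^{z\tau}T(\tau)\,\ud\tau$. So Fourier inversion
and Fubini's theorem give
\begin{equation}\label{contour}
G(is)=\frac1{2\pi i}\int_{\Re z=-1/(2t)}F(z)(A-z)^{-1}\,\ud z .
\end{equation}

We move the line to the curve
\[
z(y)=h(y)-\frac1{2t}+iy,\qquad
h(y)=\frac1{2t}\log^+\frac1{\varepsilon(1+|y|)},\qquad y\in\R .
\]
The function $h$ has compact support and $|h'|\le1/2$. Suppose that $h(y)>0$
and $z=x+iy$ with $0\le x\le h(y)$. Then
$|1+z|\le(1+x)(1+|y|)\le e^{tx}(1+|y|)$, and therefore
\[
\frac{e^{-tx}}{|1+z|}\ge\frac{e^{-2tx}}{1+|y|}\ge\varepsilon>\Phi(t).
\]
Thus $z\notin\sigma_t(A)$. This means that $z\in\rho(A)$ and
$\|(A-z)^{-1}\|\le te^{tx}$. Taking $x=0$ and using the Neumann series, we
also get $\|(A-z)^{-1}\|\le2t$ for the same $y$ and $-1/(2t)\le x\le0$. If
$h(y)=0$, then $\Re z(y)=-1/(2t)$, and the resolvent at $z(y)$ is bounded by
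$2Kt$.

Consequently Cauchy's theorem permits the deformation in \eqref{contour}, and
\[
\|(A-z(y))^{-1}\|\le2Kte^{th(y)},\qquad y\in\R .
\]
Furthermore $\Re(1+z(y))\ge1/2$, so
\[
\frac1{|1+z(y)|}\le\frac3{1+|y|}\le3\varepsilon e^{2th(y)} .
\]
Finally, by \eqref{chi},
\[
|\widehat\chi(t(z(y)+is))|\le\frac{Ce^{-3th(y)}}{1+t^2(y+s)^2}.
\]
The exponentials in these three estimates cancel, and we conclude that
\[
\|G(is)\|\le CK\varepsilon\int_\R\frac{t\,\ud y}{1+t^2(y+s)^2}
=C\pi K\varepsilon .
\]
Insert this in \eqref{red} and let $\varepsilon\downarrow\Phi(t)$.
\end{proof}

\subsection{Consequences}

The first consequence is a comparison principle.

\begin{corollary}
Let $-A_1$ and $-A_2$ generate bounded semigroups $(T_1(t))_{t\ge0}$ and
$(T_2(t))_{t\ge0}$ on Hilbert spaces. Assume that, for some $L\ge1$,
\[
\|(A_1-z)^{-1}\|\le L\|(A_2-z)^{-1}\|,\qquad\Re z\ge0 .
\]
Then $\|T_1(Ct)(I+A_1)^{-1}\|\le C\|T_2(t)(I+A_2)^{-1}\|$ for $t\ge1$, where
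$C$ depends only on $L$ and the bounds of the two semigroups.
\end{corollary}

\begin{proof}
By \eqref{et}, $e_{Lt}\ge Le_t$. Hence
$\sigma_{Lt}(A_1)\subset\sigma_t(A_2)$ and $\Phi_1(Lt)\le\Phi_2(t)$. Now
apply Propositions \ref{lower} and \ref{upper}.
\end{proof}

If only the imaginary axis is used, one obtains the following bound.

\begin{corollary}\label{axis}
Assume that $\sigma(A)\cap i\R$ is empty and that
$\|(is+A)^{-1}\|\le M(|s|)$ for $s\in\R$. Then
\[
\|T(t)(I+A)^{-1}\|\le CK^3\sup_{s\ge0}\frac{e^{-t/(10M(s))}}{1+s},
\qquad t\ge5 .
\]
\end{corollary}

\begin{proof}
Let $z=x+iy\in\sigma_t(A)$ and $m=M(|y|)$. If $x\le1/(2m)$, then
$t\le\|(A-z)^{-1}\|\le2m$ by the Neumann series. So in every case
$e^{-tx}\le e\cdot e^{-t/(2m)}$. Also $|1+z|\ge(1+|y|)/\sqrt2$. This bounds
$\Phi$, and the claim follows from Theorem \ref{thmA}.
\end{proof}

\begin{remark}\label{posinc}
Let $M$ be continuous, increasing and of positive increase, that is,
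$M(S)/M(s)\ge c(S/s)^\beta$ for $S\ge s\ge1$ and some $\beta>0$. If $M(S)=t$
and $1\le s\le S$, then
\[
\frac{e^{-t/(10M(s))}}{s}\le\frac{e^{-c(S/s)^\beta/10}}{s}\le\frac CS .
\]
So Corollary \ref{axis} gives $\|T(t)A^{-1}\|=\mathrm O(1/M^{-1}(t))$. This
is the theorem of \cite{RSS} for a singularity at infinity, which contains
those of \cite{BT} and \cite[Section 5]{BCT}.
\end{remark}

\begin{example}\label{jordan}
Corollary \ref{axis} cannot be reversed. Let $J_n$ be the nilpotent Jordan
block of size $n$, let $A_n=(1+ie^n)I-J_n$, and let $A=\bigoplus_nA_n$. Then
$-A$ generates a contraction semigroup. The norm of $(is+A_n)^{-1}$ is at
most $n$. It is at least $n/2$ for $s=-e^n$, and at most $1$ for
$|s+e^n|\ge2$. Thus $M(s)\asymp\log s$. Since
\[
\|e^{-tA_n}\|\le e^{-t}\sum_{j<n}\frac{t^j}{j!}\le2^ne^{-t/2},
\qquad\|A_n^{-1}\|\le Ce^{-n},
\]
we have $\|T(t)A^{-1}\|=\mathrm O(e^{-t/2})$. The normal semigroup in
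\cite[Example 5.2]{BCT} has the same resolvent growth on $i\R$, and it decays
like $e^{-2\sqrt t}$.
\end{example}

\section{Damped waves with prescribed decay}

Let $\Omega$ be the unit hemisphere, with latitude $\theta\in[0,\pi/2]$ and
longitude $\eta$. Its Dirichlet eigenvalues are $k(k+1)$, $k\ge1$. The
eigenfunctions are the spherical harmonics of degree $k$ which are odd across
the equator. Given $\varphi$ as in Theorem \ref{thmC}, define
\begin{equation}\label{defa}
a(\theta)=\inf_{\kappa\ge0}e^{\kappa\theta^2-\varphi(\kappa)} .
\end{equation}
This function is non-decreasing, with values in $[0,1]$, and $a(\theta)=1$
for $\theta\ge1/4$. Note that $\varphi$ is increasing and $\varphi(0)=0$. If
$\kappa>0$ and $r^2$ is the slope of a supporting line of $\varphi$ at
$\kappa$, then
\begin{equation}\label{touch}
0\le r\le\tfrac14,\qquad a(r)=e^{\kappa r^2-\varphi(\kappa)} .
\end{equation}

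\subsection{The resolvent estimate}

\begin{lemma}\label{tunnel}
There are absolute constants $c,L>0$ such that every eigenfunction $u$ of
degree $k$ satisfies
\[
\int_{\theta\ge r}|u|^2\ge c\,e^{-Lkr^2}\int_\Omega|u|^2,
\qquad0\le r\le\tfrac14 .
\]
Consequently $\int_\Omega a|u|^2\ge c\,e^{-\varphi(Lk)}\int_\Omega|u|^2$.
\end{lemma}

\begin{proof}
Increasing $r$ and changing $c$, we may assume that $r\ge\frac14k^{-1/2}$. By
orthogonality in $\eta$ we may assume that
$u=e^{im\eta}(\cos\theta)^{-1/2}f(\theta)$ with $|m|\le k$. Then
$f''+(E-W)f=0$, where
\[
E=(k+\tfrac12)^2-m^2+\tfrac14\ge k,\qquad W=(m^2-\tfrac14)\tan^2\theta .
\]
On $[0,4r]$ we have $|W|\le40k^2r^2$. Let $\omega^2=E+k^2r^2$ and
$q=|f'|^2+\omega^2|f|^2$. On the same interval,
\[
|q'|=2\,|k^2r^2+W|\,|\Re(f\overline{f'})|
\le\frac{41k^2r^2}{\omega}\,q\le41kr\,q .
\]
With $L=164$, it follows that
\[
\omega^2\int_0^r|f|^2\le\int_0^rq\le e^{Lkr^2}\int_{2r}^{3r}q .
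\]
Multiply the equation by $\rho^2\bar f$, where $\rho$ is a cut-off equal to
$1$ on $[2r,3r]$ and supported in $[r,4r]$, and integrate by parts. This gives
\[
\int_{2r}^{3r}|f'|^2\le C(\omega^2+r^{-2})\int_r^{4r}|f|^2 .
\]
Since $r^{-2}\le16k\le16\omega^2$, we obtain
$\int_0^r|f|^2\le Ce^{Lkr^2}\int_r^{4r}|f|^2$. This proves the first claim.
The second follows from \eqref{touch} with $\kappa=Lk$, because $a$ is
non-decreasing.
\end{proof}

The passage from eigenfunctions to the resolvent is a simple case of the wave
packet method, see \cite{CPSST}.

\begin{proposition}\label{resup}
One has $\sigma(A)\cap i\R=\emptyset$, and
\[
\|(is+A)^{-1}\|\le Ce^{\varphi(L(1+|s|))},\qquad s\in\R .
\]
\end{proposition}

\begin{proof}
Write $A=A_0+D$, where $D(u,v)=(0,av)$, so that $0\le D\le I$. The operator
$A_0$ is skew-adjoint with compact resolvent. Its eigenvalues
$\pm i\sqrt{k(k+1)}$ are at mutual distance at least $1$. Let $\Pi$ be the
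eigenprojection for an eigenvalue nearest to $-is$. Its index satisfies
$k\le1+|s|$. Put $\gamma=e^{-\varphi(L(1+|s|))}\le1$. An eigenvector of $A_0$
has half of its energy in the second component, so Lemma \ref{tunnel} gives
$\|D^{1/2}\Pi x\|^2\ge c\gamma\|\Pi x\|^2$.

Let $(is+A)x=y$. Taking real parts of the scalar product with $x$, we get
$\|D^{1/2}x\|^2\le\|x\|\|y\|$. By the separation of the eigenvalues,
$\|(I-\Pi)x\|\le2(\|y\|+\|D^{1/2}x\|)$. Therefore
\[
\gamma\|x\|^2\le C\big(\|D^{1/2}x\|^2+\|(I-\Pi)x\|^2\big)
\le C\big(\|x\|\|y\|+\|y\|^2\big),
\]
and so $\|x\|\le C\|y\|/\gamma$. As $A$ has compact resolvent, $is+A$ is
invertible.
\end{proof}

\subsection{Eigenvalues near the imaginary axis}

\begin{proposition}\label{eig}
For all large $m\in\mathbb N$, the operator $A$ has an eigenvalue $z_m$ with
\[
\big|z_m-i\sqrt{(m+1)(m+2)}\big|\le Ce^{-\varphi(m/4)} .
\]
\end{proposition}

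\begin{proof}
A number $z$ is an eigenvalue of $A$ if $Q(z)=-\Delta-za+z^2$ is not
injective. We work in the invariant subspace of functions of the form
$e^{im\eta}f(\theta)$. There the lowest Dirichlet eigenvalue is
$\mu^2=(m+1)(m+2)$. It is simple, with unit eigenfunction $e$ proportional to
$e^{im\eta}\sin\theta\cos^m\theta$. The next eigenvalue is
$(m+3)(m+4)\ge\mu^2+4\mu$.

We have $\int_0^{\pi/2}\sin^2\theta\cos^{2m+1}\theta\,\ud\theta\ge cm^{-3/2}$
and $\cos\theta\le e^{-\theta^2/2}$. Taking $\kappa=m/4$ in \eqref{defa}, we
find that $\varepsilon=\|ae\|$ satisfies
\[
0<\varepsilon^2\le Cm^{3/2}e^{-2\varphi(m/4)}
\int_0^\infty\theta^2e^{-m\theta^2/2}\,\ud\theta\le Ce^{-2\varphi(m/4)} .
\]
Since $\varphi$ is unbounded, $\varepsilon<1/10$ for large $m$.

Let $P$ be the orthogonal projection onto $e^\perp$, and let $Q_\perp(z)$ be
the compression of $Q(z)$ to $e^\perp$. For $|z-i\mu|\le1/2$, the real part
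of $Q_\perp(z)$ is at least $4\mu-|z^2+\mu^2|-|\Re z|\ge2\mu$. So
$Q_\perp(z)$ is invertible, with $\|Q_\perp(z)^{-1}\|\le1/(2\mu)$. Hence
$Q(z)$ fails to be injective exactly at the zeros of the holomorphic function
\[
d(z)=z^2+\mu^2-z\langle ae,e\rangle-z^2\langle Q_\perp(z)^{-1}Pae,ae\rangle .
\]
As $|z|\le2\mu$, we have $|d(z)-(z^2+\mu^2)|\le4\mu\varepsilon$. On the
circle $|z-i\mu|=5\varepsilon$ we have $|z^2+\mu^2|\ge5\mu\varepsilon$. By
Rouch\'e's theorem, $d$ has a zero inside this circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
The upper bound for $M$ follows from Proposition \ref{resup}. The lower bound
follows from Proposition \ref{eig}, because the norm of the resolvent is at
least the reciprocal of the distance to the spectrum.

Proposition \ref{resup} and Corollary \ref{axis} give
$\|T(t)A^{-1}\|\le Cr_\varphi(ct)$. Conversely, let Proposition \ref{eig}
hold for $m\ge m_0$. Given $s\ge1$, take $m=\max(m_0,\lceil4s\rceil)$. Then
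\[
\|T(t)A^{-1}\|\ge\frac{e^{-t\Re z_m}}{|z_m|}
\ge\frac cs\exp\big(-Cte^{-\varphi(s)}\big).
\]
The supremum over $s$ gives $\|T(t)A^{-1}\|\ge c\,r_\varphi(Ct)$.
\end{proof}

\begin{example}
An unbounded increasing function which is concave with slope at most $1/16$
for $s\ge s_0$ differs there by a bounded amount from the admissible function
$\varphi(s+s_0)-\varphi(s_0)$. So only the behaviour of $\varphi$ at infinity
matters, and the following rates all occur for \eqref{wave}:
\[
\begin{array}{lll}
\varphi(s)=\alpha\log s+\beta\log\log s,&\alpha>0,\ \beta\in\R:
&t^{-1/\alpha}(\log t)^{\beta/\alpha},\\[2pt]
\varphi(s)=s^\beta/16,&0<\beta\le1:&(\log t)^{-1/\beta},\\[2pt]
\varphi(s)=\beta\log\log s,&\beta>0:&\exp(-t^{1/(1+\beta)}).
\end{array}
\]
More generally, by the smooth variation theorem \cite[Theorem 1.8.2]{BGT},
a regularly varying function of index $\alpha>0$ is asymptotically equivalent
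to a function $e^\varphi$ with $\varphi'(s)\sim\alpha/s$ and
$\varphi''(s)\sim-\alpha/s^2$. Every such function is therefore comparable to
the function $M$ of \eqref{defM} for some damped wave equation on the
hemisphere.
\end{example}

\begin{thebibliography}{99}

\bibitem{AL} N. Anantharaman and M. L\'eautaud, \emph{Sharp polynomial decay
rates for the damped wave equation on the torus}, Anal. PDE \textbf{7}
(2014), 159--214.

\bibitem{BaCl} J.-B. Baillon and Ph. Cl\'ement, \emph{Examples of unbounded
imaginary powers of operators}, J. Funct. Anal. \textbf{100} (1991),
419--434.

\bibitem{BCT} C.J.K. Batty, R. Chill and Yu. Tomilov, \emph{Fine scales of
decay of operator semigroups}, J. Eur. Math. Soc. \textbf{18} (2016),
853--929.

\bibitem{BD} C.J.K. Batty and T. Duyckaerts, \emph{Non-uniform stability for
bounded semi-groups on Banach spaces}, J. Evol. Equ. \textbf{8} (2008),
765--780.

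\bibitem{BGT} N.H. Bingham, C.M. Goldie and J.L. Teugels, \emph{Regular
variation}, Cambridge University Press, 1987.

\bibitem{BT} A. Borichev and Yu. Tomilov, \emph{Optimal polynomial decay of
functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de
l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de
r\'esonance au voisinage du r\'eel}, Acta Math. \textbf{180} (1998), 1--29.

\bibitem{BC} N. Burq and H. Christianson, \emph{Imperfect geometric control
and overdamping for the damped wave equation}, Comm. Math. Phys. \textbf{336}
(2015), 101--130.

\bibitem{CPSST} R. Chill, L. Paunonen, D. Seifert, R. Stahn and Yu. Tomilov,
\emph{Non-uniform stability of damped contraction semigroups},
arXiv:1911.04804.

\bibitem{CST} R. Chill, D. Seifert and Yu. Tomilov, \emph{Semi-uniform
stability of operator semigroups and energy decay of damped waves},
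arXiv:2007.04711.

\bibitem{JS} B. Jaye and R. Sethi, \emph{Quantitative uniqueness and rough
damping on $\mathbb T^2$}, arXiv:2608.27544.

\bibitem{Jin} L. Jin, \emph{Damped wave equations on compact hyperbolic
surfaces}, Comm. Math. Phys. \textbf{373} (2020), 771--794.

\bibitem{Le} G. Lebeau, \emph{\'Equation des ondes amorties}, in: Algebraic
and geometric methods in mathematical physics, Kluwer, 1996, 73--109.

\bibitem{LM} C. Le Merdy, \emph{The similarity problem for bounded analytic
semigroups on Hilbert space}, Semigroup Forum \textbf{56} (1998), 205--224.

\bibitem{RSS} J. Rozendaal, D. Seifert and R. Stahn, \emph{Optimal rates of
decay for operator semigroups on Hilbert spaces}, Adv. Math. \textbf{346}
(2019), 359--388.

\bibitem{Sh} H. Shin, \emph{From rough local mass to logarithmic spectral
ladders for damped waves}, arXiv:2606.15218.

\bibitem{St} R. Stahn, \emph{Decay of $C_0$-semigroups and local decay of
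waves on even (and odd) dimensional exterior domains}, J. Evol. Equ.
\textbf{18} (2018), 1633--1674.

\bibitem{SF} B. Sz.-Nagy, C. Foias, H. Bercovici and L. K\'erchy,
\emph{Harmonic analysis of operators on Hilbert space}, 2nd ed., Springer,
2010.

\bibitem{TE} L.N. Trefethen and M. Embree, \emph{Spectra and pseudospectra},
Princeton University Press, 2005.

\bibitem{Wa} M. Wakaiki, \emph{Decay of operator semigroups, infinite-time
admissibility, and related resolvent estimates}, arXiv:2212.00315.

\end{thebibliography}

\end{document}
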